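\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}

\title{The Sharp Fractional Kakeya Compression in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Du \cite{Du} recently found a H\"ormander phase function in $\R^3$ that fails the worst compression condition of \cite{GGNSZ} and still has a curved Kakeya set of dimension $5/2$. We determine how far this phenomenon can go. From Airy functions we build a positive definite phase that fails worst compression and has a Kakeya set of Hausdorff and lower box dimension $13/6$, as well as one of upper box dimension at most $7/3$. We then show that $13/6$ is optimal: for every real analytic H\"ormander phase in $\R^3$, either the curves in an open set of directions can be placed in a surface, or every Kakeya set has Hausdorff dimension at least $13/6$.
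\end{abstract}

\maketitle

\section{Introduction}

Consider a real analytic phase $\phi(x,t;\xi)$, with $x,\xi\in\R^2$ and $t\in\R$, and put $G=\partial_{\xi_1}\nabla_{x,t}\phi\times\partial_{\xi_2}\nabla_{x,t}\phi$. Throughout we impose H\"ormander's conditions
\[
\det\nabla_x\nabla_\xi\phi\neq0,\qquad
\det\big[G\cdot\partial_{\xi_i}\partial_{\xi_j}\nabla_{x,t}\phi\big]_{i,j=1}^2\neq0 .
\]
Each $m=(w,\xi)\in\R^4$ determines a curve $t\mapsto(X(m,t),t)$, with position $w$ and direction $\xi$, through the equation $\nabla_\xi\phi(X,t;\xi)=w$. Let $v(m,t)=\partial_tX(m,t)$ be its velocity. H\"ormander's conditions imply that $m\mapsto(X(m,t),v(m,t))$ is a local diffeomorphism for each $t$; see \cite[Section 1.3]{GGNSZ}.

\begin{definition}
A \emph{Kakeya set} for $\phi$ is a set containing $\{(X(m,t),t):m\in E,\ t\in I\}$, where $I$ is a nondegenerate interval and the directions of the curves in $E\subset\R^4$ form a set of positive outer measure.

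A \emph{compressing graph} is an analytic map $w=W(\xi)$, defined on a nonempty open set, such that $\xi\mapsto X((W(\xi),\xi),t)$ has identically vanishing Jacobian for all $t$ in some open interval.
\end{definition}

The worst compression condition \cite[Definition 1.23]{GGNSZ} requires the curves meeting two given crossing curves to sweep out a surface while their directions fill an open set. Parametrizing these curves by their directions gives a compressing graph. A phase with no compressing graph therefore fails worst compression, and this is how failure is checked in \cite{Du}. Conversely, after shrinking, the curves of a compressing graph lie in a surface and form a two dimensional Kakeya set, as in Bourgain's example \cite{B1}.

Guo, Guth, Nadjimzadah, Shen and Zhang \cite[Theorem 1.34]{GGNSZ} proved, for semi-algebraic families, that failure of worst compression forces dimension at least $2+\kappa$, with $\kappa>0$ depending on the family. Du \cite{Du} showed that the dimension can nevertheless be $5/2$, and reports related work of Chen and Guo, which we have not seen. The lower bound in \cite{Du} concerns the particular set constructed there. Nadjimzadah \cite{N2} studied the least dimension over all Kakeya sets of a family, and showed that for quadratic families it is an integer, assuming the Kakeya conjecture for lines.

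We lower $5/2$ to $13/6$ in Theorem \ref{main}, and prove in Theorem \ref{gap} that no analytic phase can do better. So the optimal uniform value of $\kappa$ is $1/6$, and our phase has least Kakeya dimension exactly $13/6$.

The exponent comes from a quartic form attached to the family of curves. Roughly speaking, a root of multiplicity $j$ lets the curves in an $r$-square of directions lie within $r^{j+3}$ of a surface. A root of multiplicity four always produces exact surfaces, while a triple root need not.

Several ingredients are borrowed. The tensors $\cR$ and $Q$ of Section \ref{lower} are the torsion and curvature of Fels \cite{Fels}. When $\cR$ is scalar, the curves form a half-flat conformal four-manifold \cite{Gr,CDT}, and the distribution in Lemma \ref{scalar} is its twistor distribution \cite{AN}; we prove the facts about it that we need. Our counting follows the pattern of Bourgain's $7/3$ argument \cite{B2}, its curved version by Sogge \cite{So}, and Wolff's hairbrush and two-ends arguments \cite{W}. It is combined with the multilinear Kakeya inequality \cite{BCT,BG,Zh,ZK}. The treatment of three-parameter families follows the distinction between coney, planey and twisty families in \cite{N1}.

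\section{A Family of Curves}

For $a,b\in\R^2$ write $a\wedge b=a_1b_2-a_2b_1$. Let $A(p)\in\R^2$ solve the Airy equation
\[
A''=pA,\qquad A(1)=(1,0),\qquad A'(1)=(0,1),
\]
so that $A\wedge A'=1$. Set
\[
Y(p,\tau)=\int_0^\tau e^{r-r^3/3}(-r,1)\,dr+\int_1^pe^{r\tau-\tau^3/3}A(r)\,dr .
\]
By the Airy equation, $\partial_pY=e^{p\tau-\tau^3/3}A$ and $\partial_\tau Y=e^{p\tau-\tau^3/3}(A'-\tau A)$. For $(p,q,t)$ near $(1,0,0)$, let $\tau=\tau(p,q,t)$ be the small solution of $p\tau-\tau^3/3=q-t$. Our curves and their directions are
\begin{equation}\label{curves}
X=w+\Gamma,\qquad \Gamma(p,q,t)=e^tY(p,\tau),\qquad \xi(p,q)=e^{-q}\big(A_2'(p),-A_1'(p)\big).
\end{equation}
At $(p,q)=(1,0)$ we have $\xi=\xi_0:=(1,0)$ and $d\xi=(-dq,-dp)$. Hence $(p,q)$ is a local coordinate system for the directions.

In this section and the next, differentials are taken with $t$ fixed. Then
\begin{equation}\label{dG}
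dq=\tau\,dp+(p-\tau^2)\,d\tau,\qquad d\Gamma=e^q\big[(dp-\tau\,d\tau)A+d\tau\,A'\big].
\end{equation}
Since $\xi\cdot z=e^{-q}z\wedge A'$, we get $\xi\cdot d\Gamma=d(p-\tau^2/2)$. So the phase
\begin{equation}\label{phase}
\phi(x,t;\xi)=(x-\Gamma)\cdot\xi+p-\tau^2/2
\end{equation}
satisfies $\nabla_\xi\phi=x-\Gamma$, and its curves are \eqref{curves}. At $(p,q)=(1,0)$, \eqref{dG} gives $d\Gamma=(dp,dq)-t\,d\xi+O(t^2)$. Therefore $\nabla_\xi^2\partial_t\phi$ is the identity at $t=0$, $\xi=\xi_0$. Thus $\phi$ is a translation invariant, positive definite H\"ormander phase near this point.

Given a function $\lambda(p,q)$ with $N:=1-p\lambda^2\neq0$, define
\[
\Omega_\lambda=\frac{e^q}{N}(A+\lambda A')(dp-\lambda\,dq),\qquad
f(p,\lambda)=-N-\frac{\lambda^3}{N},\qquad g(p,\lambda)=\frac{\lambda^4}{N}.
\]
Differentiating the $\R^2$-valued form $\Omega_\lambda$ and using $A''=pA$ gives
\begin{equation}\label{dO}
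d\Omega_\lambda=-\frac{e^q}{N^2}\Big[(\lambda_p-f)\big((1+p\lambda^2)A+2\lambda A'\big)+(\lambda_q-g)\big(2p\lambda A+(1+p\lambda^2)A'\big)\Big]dp\wedge dq .
\end{equation}
The two vectors in this formula have wedge product $N^2$, so they are independent.

\begin{lemma}\label{nograph}
The phase \eqref{phase} has no compressing graph. In particular it fails worst compression.
\end{lemma}

\begin{proof}
Let $w=W(p,q)$ be any smooth graph. Write $dW=-e^q(\alpha A+\gamma A')$ with scalar $1$-forms $\alpha,\gamma$, and put $\beta=dq-p\gamma$ and $\eta=dp-\alpha$. By \eqref{dG},
\begin{gather*}
dp-\tau\,d\tau-\alpha=(\eta-\tau\gamma)-\tau(d\tau-\gamma),\\
(p-\tau^2)(d\tau-\gamma)=(\beta-\tau\alpha)-\tau(\eta-\tau\gamma).
\end{gather*}
Hence, on the graph,
\begin{equation}\label{jac}
dX_1\wedge dX_2=\frac{e^{2q}}{p-\tau^2}\,(\eta-\tau\gamma)\wedge(\beta-\tau\alpha).
\end{equation}
Suppose that the graph is compressing. Since $\tau$ varies with $t$, we have
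\[
\eta\wedge\beta=\gamma\wedge\alpha=\gamma\wedge\beta+\eta\wedge\alpha=0,
\qquad\text{and so}\qquad dp\wedge dq=\alpha\wedge\beta+p\,\eta\wedge\gamma .
\]

If $\alpha\wedge\beta\equiv0$, then $\eta\wedge\gamma\ne0$. The three equations give $(\alpha,\beta)=\lambda(\gamma,\eta)$ for some $\lambda$, which must be zero. Then $dW=-e^qp^{-1}A'\,dq$, and this form is not closed.

Otherwise $\alpha\wedge\beta\neq0$ on an open set, and there $(\gamma,\eta)=\lambda(\alpha,\beta)$ for some function $\lambda$. This means $dp=\alpha+\lambda\beta$ and $dq=\beta+p\lambda\alpha$, or equivalently $N\neq0$ and $dW=-\Omega_\lambda$. By \eqref{dO}, $\lambda_p=f$ and $\lambda_q=g$. Equality of the mixed partials of $\lambda$ gives
\[
0=f_\lambda g-g_p-g_\lambda f=\frac{4\lambda^3}{N}.
\]
So $\lambda\equiv0$, which contradicts $\lambda_p=f(p,0)=-1$.
\end{proof}

\begin{theorem}\label{main}
The positive definite H\"ormander phase \eqref{phase} has no compressing graph. For each small $\varepsilon>0$ there are compact sets $E,E'\subset\R^4$ with the following properties, where $K$ and $K'$ are the unions of the corresponding curves over $|t|\le\varepsilon$.
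\begin{enumerate}
\item Whenever $|\xi-\xi_0|\le\varepsilon$, each of $E$ and $E'$ contains a point $(w,\xi)$ with $|w|\lesssim\varepsilon$.
\item $\dim_PE=\dim_PE'=2$.
\item $\dim_HK=\underline{\dim}_BK=13/6$.
\item $\overline{\dim}_BK'\le7/3$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{gap}
Let $\phi$ be any real analytic H\"ormander phase in $\R^3$ with no compressing graph. Then every Kakeya set for $\phi$ has Hausdorff dimension at least $13/6$.
\end{theorem}

We do not know whether $7/3$ is the best value for the upper box dimension.

The sets $E$ and $E'$ are built from approximate solutions of $dW=-\Omega_\lambda$. Fix $\zeta_0=(p_0,q_0)$ near $(1,0)$, a point $w_0$ and a small number $\lambda_0$. Let $\ell(p)$ solve $\ell'=f(p,\ell)$ with $\ell(p_0)=\lambda_0$, and put
\[
\lambda(p,q)=\ell(p)+g(p_0,\lambda_0)(q-q_0),\qquad W(\zeta)=w_0-\int_{[\zeta_0,\zeta]}\Omega_\lambda ,
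\]
where the integral is along the straight segment. We call $W$ the \emph{patch} with data $(\zeta_0,w_0,\lambda_0)$. Patches have uniformly bounded derivatives.

Within distance $r$ of $\zeta_0$, both $\lambda_p-f$ and $\lambda_q-g$ are $O(r)$. If $\lambda_0=0$, then $\lambda_p=f$ and $\lambda_q-g=-\lambda^4/N=O(r^4)$. By \eqref{dO} and the homotopy formula in the Poincar\'e lemma,
\begin{equation}\label{patch}
dW+\Omega_\lambda=O(r^{k+1}),\qquad\text{with $k=1$ in general and $k=4$ if $\lambda_0=0$.}
\end{equation}

Take a square of side $r_0\sim\varepsilon$ centered at $(1,0)$ whose image under $\xi$ contains the disc $|\xi-\xi_0|\le\varepsilon$. Subdivide it into nested grids of sides $r_0>r_1>\cdots$. To each closed grid square we attach a patch based at its center. The first patch has $w_0=0$ and $\lambda_0=0$. For every later square, $w_0$ is the value of its parent's patch at its center. The remaining choices are as follows.
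\begin{itemize}
\item For $E$, take $r_{j+1}\le r_j^6$ and always $\lambda_0=0$.
\item For $E'$, take $r_{j+1}=r_j/2$, and let $\lambda_0$ be the value of the parent's $\lambda$ at the center of the square. Then $|\lambda_0|\lesssim\sum_jr_j\lesssim\varepsilon$.
\end{itemize}
Let $E_j$ (respectively $E_j'$) be the union of the graphs of the patches of generation $j$ over their squares. Let $E$ (respectively $E'$) be the set of limit points of sequences whose $j$th term lies in $E_j$ (respectively $E'_j$).

These sets are compact and satisfy (1). They lie within $O(r_{j+1})$ of $E_j$ and $E_j'$. So for $r_{j+1}\le r\le r_j$ they are covered by $O(r^{-2})$ balls of radius $r$. Together with (1), this proves (2).

\section{$\dim_HK\le13/6$}

Consider a patch over a square of side $r$, and fix $t$. Expression \eqref{jac} vanishes when $dW$ is replaced by $-\Omega_\lambda$, because then $\eta-\tau\gamma=\lambda(\beta-\tau\alpha)$. By \eqref{patch}, the Jacobian of $X$ on the patch is therefore $O(r^{k+1})$ on any fixed dilate of the square.

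We also have $\partial_qX_2\sim1$, since $\partial_q\Gamma$ is close to $(0,1)$ and $\partial_qW$ is small. In the coordinates $(p,X_2)$, the derivative of $X_1$ in $p$ is thus $O(r^{k+1})$. Hence the image of the square lies within $O(r^{k+2})$ of an arc of length $O(r)$, and is covered by $O(r^{-k-1})$ discs of radius $r^{k+2}$.

Summing over $O(r^{-k-2})$ values of $t$ and $O(r^{-2})$ squares, we find that the curves of generation $j$ are covered by
\begin{equation}\label{cover}
O(r_j^{-2k-5})\ \text{ balls of radius }\ r_j^{k+2}.
\end{equation}
For $E$ we have $k=4$, and $E$ lies within $O(r_j^6)$ of $E_j$. So $K$ is covered by $O(r_j^{-13})$ balls of radius $r_j^6$, and $\dim_HK\le\underline{\dim}_BK\le13/6$.

For $E'$, compare a patch $(W,\lambda)$ on a square of side $r$ with its child $(\widetilde W,\widetilde\lambda)$. They agree at the center of the child's square. On that square, $d\lambda$ and $d\widetilde\lambda$ both differ by $O(r)$ from the value of $f\,dp+g\,dq$ at the center. So $\lambda-\widetilde\lambda=O(r^2)$. By \eqref{patch}, $dW-d\widetilde W=O(r^2)$, and hence $W-\widetilde W=O(r^3)$.

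It follows that $E'$ lies within $O(r_j^3)$ of $E_j'$. Now \eqref{cover} with $k=1$, at every dyadic scale $r_j$, gives $\overline{\dim}_BK'\le7/3$. To finish Theorem \ref{main}, it remains to prove Theorem \ref{gap}.

\section{$\dim_HK\ge13/6$}\label{lower}

From now on $\phi$ is any analytic H\"ormander phase with no compressing graph, and $K$ is a Kakeya set with parameter set $E$ and time interval $I$. Locally, the curves are the solutions of an analytic system $\ddot x=F(t,x,\dot x)$. The curves through a given point $(x,t)$ are parametrized by their velocities, and we call this set of curves a \emph{velocity plane}.

The one Kakeya estimate that we quote is the following. It is the Loomis--Whitney case of the multilinear Kakeya inequality for varieties, and goes back to \cite[Section 7]{BG}.

\begin{theorem}[\cite{Zh}; see also {\cite[Theorem 1.7]{ZK}}]\label{mk}
Let $H\subset\R^3$ be an algebraic curve with unit tangent $\mathbf t$. Then, summing over unit lattice cubes $\square$,
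\[
\sum_\square\Big(\int_{(H\cap\square)^3}|\mathbf t(a)\wedge\mathbf t(b)\wedge\mathbf t(c)|\,da\,db\,dc\Big)^{1/2}\lesssim(\deg H)^{3/2}.
\]
\end{theorem}

We also use the o-minimality of restricted analytic functions \cite{DM}: the sets in a definable family have boundedly many connected components. All sets to which we apply this are defined using finitely many fixed analytic functions on compact domains, with real parameters.

\subsection{Localization}

Choose a connected analytic submanifold $Z\subset\R^4$ of least dimension such that the directions of $E\cap Z$ have positive outer measure. Replace $E$ by $E\cap Z$. Then $\dim Z\ge2$.

Suppose that $a$ is analytic on $Z\times I$ and not identically zero. The set $\{m:a(m,\cdot)\equiv0\}$ lies in a countable union of submanifolds of lower dimension, so we may remove it from $E$. Every other $m$ lies in one of countably many balls $B$ such that $|a|$ is bounded below on $B\times I'$ for some subinterval $I'$. Thus we may shrink $Z$ and $I$ so that $|a|\gtrsim1$, while keeping a set of directions of positive outer measure.

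The words \emph{after localizing} refer to this operation. It is applied to finitely many functions, none depending on the scale $\delta$ introduced below, and all these reductions are made first. Finally we take $Z$ and $I$ very small compared with the domain on which the resulting bounds hold. In particular, for $s,t\in I$,
\begin{equation}\label{two}
|t-s|\,|m-m'|\lesssim|X(m,s)-X(m',s)|+|X(m,t)-X(m',t)| .
\end{equation}

If $\dim Z=2$, then after localizing $Z$ is a graph over the directions. It is not compressing, so after localizing again $(m,t)\mapsto(X,t)$ is a local diffeomorphism on $Z\times I$. Then $K$ has positive outer measure. We may therefore assume that $\dim Z$ is $3$ or $4$.

We record a counting fact. Let $\Sigma$ be a surface from a fixed compact analytic family, and suppose that $\xi$ has rank at most one on $\Sigma$. The directions of a piece of $\Sigma$ of diameter $O(\theta)$ form a set with $O(1)$ components and, by Crofton's formula, length $O(\theta)$. So, for $\delta\le r\lesssim\theta$,
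\begin{equation}\label{leafcount}
\text{the $r$-neighborhood of this piece has $O(\theta r\delta^{-2})$ $\delta$-separated directions.}
\end{equation}

\subsection{Jacobi fields}

We identify a tangent vector at $m$ with the corresponding \emph{Jacobi field} $y(t)=d_mX(m,t)$, which solves $y''=F_xy+F_vy'$. Call $u(t)$ \emph{parallel} along $m$ if $u'=\frac12F_vu$, and let $P$ denote the resulting parallel transport. Put
\[
\cR=F_x-\tfrac12\tfrac{d}{dt}F_v+\tfrac14F_v^2,\qquad Q(t,x,v;u)=u\wedge F_{vvv}(u,u,u).
\]
The Jacobi equation becomes $(P^{-1}y)''=P^{-1}\cR y$. If $\cR$ is scalar, the Jacobi fields that are everywhere proportional to a given parallel field form a plane. In that case every Jacobi field vanishing at some time lies in such a plane.

A \emph{line field} is an analytic unit vector $e(m,t)\in\R^2$ on $Z\times I$ such that the vector $V=e\cdot\partial_v$ in the velocity plane is tangent to $Z$. After localizing, $e$ is either \emph{straight}, meaning $Ve\equiv0$, or \emph{curved}, meaning $|e\wedge Ve|\gtrsim1$. For each $m$, the Jacobi fields everywhere proportional to $e(m,\cdot)$ form a space $D(m)$ of dimension at most two. We call $e$ \emph{coherent} if $D(m)$ is always a plane tangent to $Z$.

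\begin{lemma}\label{leaves}
If $e$ is straight and coherent, then $D$ is integrable. Its leaves meet the velocity planes in straight segments of direction $e$, and $\xi$ has rank at most one on each leaf.
\end{lemma}

\begin{proof}
The plane $D(m)$ contains the Jacobi field that vanishes at time $t$ and has derivative $e$ there. So $V$ is a $t$-dependent section of $D$. Let $T=\partial_t+v\cdot\partial_x+F\cdot\partial_v$, which is just $\partial_t$ in the coordinates $(m,t)$. Then $U=[V,T]$ is also a section of $D$. Its $x$-component is $e$, so $V$ and $U$ span $D$.

The $x$-component of $[V,U]$ is $Ve=0$. Hence the bracket of any two sections of $D$ is a Jacobi field whose value at time $t$ is proportional to $e(m,t)$. This holds for every $t$, so the bracket lies in $D$.

The leaves contain the integral curves of $V$, which are straight. On a leaf, $X(\cdot,t)$ has rank one for all $t$. If $\xi$ had rank two at some point of a leaf, we would have a compressing graph.
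\end{proof}

\begin{lemma}\label{scalar}
Suppose that $\dim Z=4$ and $\cR$ is scalar.
\begin{enumerate}
\item[(a)] Suppose that $Q\equiv0$. For each $m$ and each nonzero parallel field $u$ along $m$, there is a surface through $m$ on which $\xi$ has rank at most one and which contains, for every $t$, the segment through $m$ of direction $u(t)$ in the velocity plane. These surfaces form an analytic family.
\item[(b)] Suppose that $Q\not\equiv0$. After localizing, $Q=Q^*\prod_i(u\wedge e_i)^{j_i}$, where $Q^*$ is a definite form in $u$ and the $e_i$ are pairwise transverse line fields. Each $e_i$ is coherent, and $e_i$ is straight if $j_i=4$.
\item[(c)] Fix a point $(x_s,s)$ and a solution $\gamma$. Let $m(t)$ be the curve through $(x_s,s)$ and $(\gamma(t),t)$. Let $c(t)$ be its velocity at time $s$ and $v$ its velocity at time $t$, and suppose that $u=\dot\gamma(t)-v\neq0$. Then the direction of $\dot c(t)$ turns at a rate comparable to
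\[
|u|^2\,\Big|\int_0^1(1-r)^2\,Q\big(t,\gamma(t),v+ru;u/|u|\big)\,dr\Big| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On the space of $(t,x,v,u)$ with $u\neq0$, consider the vector fields
\begin{gather*}
T=\partial_t+v\cdot\partial_x+F\cdot\partial_v+\tfrac12F_vu\cdot\partial_u,\qquad V=u\cdot\partial_v,\qquad S=u\cdot\partial_u,\\
U=[V,T]=u\cdot\partial_x+\tfrac12F_vu\cdot\partial_v+\tfrac12F_{vv}(u,u)\cdot\partial_u .
\end{gather*}
One computes $[S,T]=0$, $[S,V]=V$, $[S,U]=U$ and
\[
[V,U]=\tfrac12F_{vvv}(u,u,u)\cdot\partial_u,\qquad [T,U]=-\cR V+L\cdot\partial_u
\]
for some $L$. By the Jacobi identity, $[V,[T,U]]=[T,[V,U]]$. The right side has no $\partial_v$-component, and that of the left side is $-(V\cR)u-L$. So $L$ is proportional to $u$. Therefore the flow of $T$ preserves $\mathcal D=\operatorname{span}(V,U,S)$. Moreover, $[V,U]\in\mathcal D$ exactly where $Q=0$.

(a) Here $\operatorname{span}(T,V,U,S)$ is integrable. Its leaves project to surfaces in the space of curves, whose tangent planes consist of the Jacobi fields proportional to $u$. Conclude as in Lemma \ref{leaves}.

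(b) Localize so that the multiplicities of the roots of $Q$ are constant. This gives the factorization. The zero set of $Q$ is invariant under the flow of $T$. So each $e_i$ is proportional to a parallel field, and hence coherent.

Write $Q=\sum_k\binom4kQ_ku_1^{4-k}u_2^k$. With subscripts after the comma denoting derivatives in $v$,
\[
Q_0=F_{2,111},\qquad 4Q_1=3F_{2,112}-F_{1,111},\qquad 2Q_2=F_{2,122}-F_{1,112}.
\]
It follows that
\[
\partial_{v_2}^2Q_0-2\partial_{v_1}\partial_{v_2}Q_1+\partial_{v_1}^2Q_2=0 .
\]
If there is a root of multiplicity four, rotate the coordinates so that it is $(1,0)$ at a given point. Nearby, $Q=a(u_2-\lambda u_1)^4$ with $a\ne0$, and $\lambda=0$ at the point. The last identity reads $2a(\partial_{v_1}\lambda)^2=0$ there. So the root is straight.

(c) The Jacobi field $y=\dot m(t)$ has $y(s)=0$, $y'(s)=\dot c(t)$ and $y(t)=u$. It is proportional to a parallel field, so $y'(t)=\frac12F_vu+bu$ for a scalar $b$. Consequently
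\[
\dot v=F(v)+\tfrac12F_vu+bu,\qquad \dot u=F(v+u)-F(v)-\tfrac12F_vu-bu .
\]
The derivative of the path $t\mapsto(t,\gamma(t),v,u)$ is therefore $T+U+bV-bS+M\cdot\partial_u$, where
\begin{align*}
M&=F(v+u)-F(v)-F_vu-\tfrac12F_{vv}(u,u)\\
&=\tfrac12\int_0^1(1-r)^2F_{vvv}(v+ru)(u,u,u)\,dr .
\end{align*}
Move this path to time $s$ along the flow of $T$. We obtain a path $(s,x_s,c(t),\tilde u(t))$, where $\tilde u=Pu$ is proportional to $\dot c$. Its derivative lies in $\mathcal D+PM\cdot\partial_u$. That derivative has no $x$-component, so it involves no $U$. Hence $\tilde u\wedge\dot{\tilde u}=(\det P)\,u\wedge M$, which proves (c).
\end{proof}

\subsection{Discretization and counting}

Suppose that $\dim_HK<13/6-\kappa$ for some $\kappa>0$. The \emph{cell} of a pair $(m,t)$, with $t\in\delta\mathbb Z$, consists of $t$ and the $\delta$-grid square containing $X(m,t)$.

Cover $K$ by small balls of dyadic radii, with at most $\delta^{-13/6+\kappa}$ of each radius $\delta$. Each curve spends time $\gtrsim(\log\frac1\delta)^{-2}$ in the balls of some one radius $\delta$. By subadditivity, one $\delta$ serves a set of directions of outer measure $\gtrsim(\log\frac1\delta)^{-2}$. So along a sequence $\delta\to0$ we find a set $\mathbb T\subset E$ with $\delta$-separated directions and a set
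\[
\mathcal I\subset\mathbb T\times(I\cap\delta\mathbb Z),\qquad|\mathcal I|\ge\delta^{-3+o(1)},
\]
that occupies $O(\delta^{-13/6+\kappa})$ cells.

For quantities that may be random, $A\lessapprox B$ means that $A\le\delta^{-o(1)}B$ with probability $1-o(1)$. A statement holds \emph{frequently} if, along a subsequence, it holds on an event whose probability is bounded below. We pass to subsequences freely.

Put $h_0(m)=m$. In the situation of Lemma \ref{scalar}(b), each straight root gives a foliation by Lemma \ref{leaves}. Let $h_1,h_2,\dots$ be submersions to $\R^2$ whose fibers are the leaves of these foliations. In all other situations only $h_0$ is present.

For $\cJ\subset\mathcal I$, let $\theta_i(\cJ)$ be the least number $\ge\delta$ that bounds the diameter of the values of $h_i$ in each cell of $\cJ$. Let $\rho(\cJ)$ be the least number $\ge\delta$ such that the velocities in each cell lie in a strip of that width. With $\eta=(\log\frac1\delta)^{-1/2}$, fix a nonempty $\cJ\subset\mathcal I$ that maximizes
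\[
|\cJ|\,\Big(\rho(\cJ)\prod_i\theta_i(\cJ)\Big)^{-\eta}.
\]
Then $|\cJ|\gtrapprox\delta^{-3}$. Let $\rho$ and $\theta_i$ be its parameters. Fix a strip of width $\rho$ for each cell, and let $n(m,t)$ be a unit vector along the strip of the cell of $(m,t)$. Set
\[
\theta=\theta_0,\qquad J=\min_i\frac{\theta_i}{\theta}\le1,\qquad\mu=\delta^{-5/6-\kappa},\qquad\nu=\frac{\mu\delta}{\theta}.
\]
Our aim is to contradict the identity
\begin{equation}\label{aim}
\nu\theta=\delta^{1/6-\kappa}.
\end{equation}

Choose $(m_1,s)\in\cJ$ uniformly at random. Then choose $t$ uniformly among the times with $(m_1,t)\in\cJ$. Choose $m_0$ uniformly from the cell of $(m_1,s)$, and $m_2$ uniformly from the cell of $(m_1,t)$. Each of $(m_0,s)$, $(m_1,t)$ and $(m_2,t)$ is then uniform in $\cJ$.

By Markov's inequality, both cells contain $\gtrapprox\mu$ curves and $m_1$ has $\gtrapprox\delta^{-1}$ times. In particular $|s-t|\gtrapprox1$. A cell contains $O(\theta^2\delta^{-2})$ curves, so $\theta\gtrapprox\delta^{7/12}$.

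Let $(m,t)$ be uniform in $\cJ$, and let a point $a$ and a line $l$ be independent of $m$ given the cell. Then
\begin{equation}\label{nc}
\theta_i\lessapprox\delta+|h_i(m)-a|,\qquad\rho\lessapprox\delta+\dist(v(m,t),l).
\end{equation}
Indeed, suppose one of these fails by a factor $\delta^{-\epsilon}$ frequently. Choosing the best $a$ or $l$ in each cell gives a subset of size $\gtrsim|\cJ|$ with one parameter smaller by a factor $O(\delta^\epsilon)$. Since $\delta^{\epsilon\eta}\to0$, this contradicts maximality.

In particular, the \emph{chord} $u=v(m_2,t)-v(m_1,t)$ satisfies
\begin{equation}\label{chord}
\theta\lessapprox|u|\lesssim\theta,\qquad u=\pm|u|\,n(m_1,t)+O(\rho).
\end{equation}

Fix $i$ with $\theta_i=J\theta$. A \emph{box} is a set of $m$ lying in a ball of radius $O(\theta)$, with $h_i(m)$ in a ball of radius $O(\theta_i)$. A box contains $O(J\theta^2\delta^{-2})$ curves of $\mathbb T$. This is clear for $i=0$, and follows from \eqref{leafcount} otherwise.

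\begin{lemma}\label{count}
\begin{enumerate}
\item[(a)] If frequently $m_2$ lies in a set of at most $A\theta^2\delta^{-2}$ curves determined by $m_1$, then $\nu\lessapprox A$. In particular, $\nu\lessapprox J$.
\item[(b)] $\nu\rho\lessapprox J\delta$.
\item[(c)] If frequently $t$ lies in a union of $O(1)$ intervals of length $\ell$ determined by $(m_0,m_2,s)$, then $\nu^2\lessapprox J\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{two}, two curves at distance $\gtrapprox\theta$ share $\lessapprox\theta^{-1}$ cells. So there are $\lessapprox\delta^{-2}\cdot A\theta^2\delta^{-2}\cdot\theta^{-1}$ relevant triples $(m_1,m_2,t)$. Each has probability $\lessapprox\delta^3/\mu$, and so $1\lessapprox A/\nu$. The last assertion holds because $m_2$ lies in a box about $m_1$.

(b) If $\rho\lessapprox\delta$, this follows from (a). So assume that $\rho\ge\delta^{1-\epsilon_0}$ for some $\epsilon_0>0$. By \eqref{nc}, three independent velocities from a random cell span a triangle of area $\gtrapprox\theta\rho$. The triple wedge product of the corresponding tangents is comparable to this area. Moving the velocities by $O(\delta)$ changes it by only $O(\theta\delta)$. Hence there is a set of cells $z$, carrying half of $\cJ$, such that $z$ contains $d(z)\gtrapprox\mu$ curves and the sum of the wedge products over its triples is $\gtrapprox d(z)^3\theta\rho$.

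Cover $\mathbb T$ by boundedly overlapping boxes $B$ so that the curves of each cell lie in a single box. Fix $\epsilon>0$ and cut $I$ into intervals of length $\delta^\epsilon$. On each interval, replace each curve by a Taylor polynomial of degree $O(1/\epsilon)$. This changes positions and velocities by $O(\delta)$.

Apply Theorem \ref{mk} to the union of the polynomial curves of a box, using cubes of side $C\delta$ from a bounded number of shifted grids. Summing over boxes and intervals gives
\[
\delta^{-3}(\mu\theta\rho)^{1/2}\lessapprox\sum_zd(z)^{3/2}(\theta\rho)^{1/2}
\lessapprox\delta^{-\epsilon}\sum_B|\mathbb T\cap B|^{3/2}\lesssim\delta^{-2-\epsilon}(J\theta^2\delta^{-2})^{1/2}.
\]
Since $\epsilon$ is arbitrary, (b) follows.

(c) There are $O(\delta^{-2})$ choices of $m_0$. Given $m_0$, there are $O(J\theta^2\delta^{-2})$ choices of $m_2$, since it lies in a box about $m_0$. There are $O(\delta^{-1})$ choices of $s$, and then $O(1+\ell/\delta)$ choices of $t$. By \eqref{two}, $\lessapprox1$ choices of $m_1$ remain. Each outcome has probability $\lessapprox\delta^4\mu^{-2}$, so $\nu^2\lessapprox J(\ell+\delta)$. The term $\delta$ can be dropped, because $\nu\gtrsim\delta^{1/6}$ by \eqref{aim}.
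\end{proof}

Set $\sigma=\delta/(\theta\nu^3)$. From \eqref{aim} and Lemma \ref{count} we get
\begin{equation}\label{sigma}
\theta,\ \nu\gtrapprox\delta^{1/6},\qquad\delta\le\rho\lessapprox\sigma\theta,\qquad\sigma^{1/2}\lesssim\delta^{1/12}\min(\nu,\theta).
\end{equation}
For the last bound, note that $\sigma/\nu^2=\delta\theta^4/(\nu\theta)^5$ and $\sigma/\theta^2=\delta/(\nu\theta)^3$.

Given $(m_0,m_2,s)$, let $m(t')$ be the curve that meets $m_0$ at time $s$ and $m_2$ at time $t'$, where such a curve exists near $Z$. Let $c(t')$ be its velocity at time $s$. The map sending a curve to its position at time $s$ and its mean velocity on $[s,t]$ is uniformly a local diffeomorphism. So $m(t)$ exists and $|m(t)-m_1|\lessapprox\delta$. In particular,
\begin{equation}\label{instrip}
c(t)\ \text{lies within $\lessapprox\rho$ of the axis of the strip of the cell of }(m_0,s).
\end{equation}
The Jacobi field $\dot m(t)$ vanishes at time $s$ and has derivative $\dot c(t)$ there. At time $t$ it equals the chord $u$, up to an error $\lessapprox\delta$. Hence $|\dot c(t)|\gtrapprox\theta$.

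Let $y_s$ be the Jacobi field along $m_1$ with $y_s(s)=0$ and $y_s'(s)=n(m_1,s)$.

\begin{lemma}\label{match}
$|y_s(t)\wedge n(m_1,t)|\lessapprox\sigma$.
\end{lemma}

\begin{proof}
Suppose that the left side frequently exceeds $\delta^{-\epsilon}\sigma$. By \eqref{chord} and \eqref{sigma}, we then have $|y_s(t)\wedge u|\gtrapprox\delta^{-\epsilon}\sigma\theta$. On Jacobi fields vanishing at $s$, the linear map $y'(s)\mapsto y(t)$ is bounded. It follows that frequently
\[
|\dot c(t)\wedge n(m_0,s)|\ge\delta^{-\epsilon/2}\sigma\theta .
\]
Consider the times at which this inequality holds and $c$ is within $\delta^{-\epsilon/4}\rho$ of the axis in \eqref{instrip}. They form $O(1)$ intervals. On each interval the signed distance to the axis is monotone, so its length is $O(\delta^{\epsilon/4}\rho/(\sigma\theta))$. Parts (b) and (c) of Lemma \ref{count} give
\[
\nu^2\lessapprox\delta^{\epsilon/4}\frac{\delta}{\nu\sigma\theta}=\delta^{\epsilon/4}\nu^2,
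\]
which is absurd.
\end{proof}

\begin{lemma}\label{fields}
Let $e_1,\dots,e_k$ be fixed, pairwise transverse line fields, assumed straight if $\dim Z=3$. It is impossible that $\min_i|n(m_1,t)\wedge e_i(m_1,t)|\lessapprox\sigma^{1/2}$.
\end{lemma}

\begin{proof}
Suppose otherwise, and assign to each $(m,t)\in\cJ$ the index $i$ that attains the minimum. The pairs $(m_1,t)$ and $(m_2,t)$ have the same strip, and $Z$ is small, so with probability $1-o(1)$ they have the same index. Thus $|e_i(m_1,t)\wedge e_i(m_2,t)|\lessapprox\sigma^{1/2}$, and the chord makes an angle $\lessapprox\sigma^{1/2}$ with $e_i$. If $e_i$ were curved, this wedge product would be $\gtrapprox\theta$, contrary to \eqref{sigma}. So with probability $1-o(1)$ the index belongs to a straight field.

The times $s$ and $t$ are independent and identically distributed given $m_1$. By Cauchy--Schwarz, there is one straight field $e=e_i$ such that frequently both $(m_1,s)$ and $(m_1,t)$ have index $i$. Define the analytic function
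\[
\Delta(m,s,t)=y(t)\wedge e(m,t),
\]
where $y$ is the Jacobi field along $m$ with $y(s)=0$ and $y'(s)=e(m,s)$. By Lemma \ref{match}, frequently $|\Delta(m_1,s,t)|\lessapprox\sigma^{1/2}$.

If $\Delta\not\equiv0$, then some $\partial_t^j\Delta$ does not vanish identically on $\{s=t\}$. After localizing, it is bounded away from zero on $Z\times I^2$. For fixed $(m_1,s)$, the bound on $\Delta$ then holds for only $\lessapprox1+\sigma^{1/(2j)}\delta^{-1}$ times $t$. This is too few, since $m_1$ has $\gtrapprox\delta^{-1}$ times.

So $\Delta\equiv0$. The fields $y$ for different $s$ are tangent to $Z$ and span at least a plane, so $e$ is coherent. By Lemma \ref{leaves}, frequently $m_2$ lies within $\lessapprox\sigma^{1/2}\theta$ of the leaf through $m_1$. Now \eqref{leafcount} and Lemma \ref{count}(a) give $\nu\lessapprox\sigma^{1/2}$, contradicting \eqref{sigma}.
\end{proof}

\subsection{Proof of Theorem \ref{gap}}

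We reach a contradiction in each of four cases.

\medskip\noindent\emph{Case 1: $\dim Z=3$.}
Velocity planes at different times are transverse, so $T_mZ$ contains the tangent plane of at most one of them. After localizing, $Z$ meets each velocity plane transversally in a curve, with unit tangent $e$. The velocities in a cell lie within $O(\delta)$ of one such curve.

If $e$ is straight, then $|n\wedge e|\lessapprox\rho/\theta\lessapprox\sigma$ by \eqref{chord}, which contradicts Lemma \ref{fields}.

If $e$ is curved, take three independent velocities from a random cell. By \eqref{nc} they are at mutual distances $\gtrapprox\theta$, so they span a triangle of area $\gtrapprox\theta^3$. Hence $\rho\gtrapprox\theta^2$. Lemma \ref{count} then gives $(\nu\theta)^2\lessapprox\nu\theta^2\lessapprox\delta$, contradicting \eqref{aim}.

\medskip\noindent\emph{Case 2: $\dim Z=4$ and $\cR$ is not identically scalar.}
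Localize so that the quadratic form $n\mapsto n\wedge\cR n$ is nowhere the zero form, and so that its discriminant vanishes either identically or nowhere. Its real null directions are then at most two transverse line fields $e_i$. For unit vectors $n$,
\[
\min_i|n\wedge e_i|^2\lesssim|n\wedge\cR n| ,
\]
where the minimum is read as $1$ if there are no such fields. By Lemma \ref{fields}, it suffices to prove that $|n\wedge\cR n|\lessapprox\sigma$ for $n=n(m_1,s)$.

Choose a further independent time $s'$ of $m_1$, and put $g=y_s\wedge y_{s'}$. Applying Lemma \ref{match} twice gives $|g(t)|\lessapprox\sigma$. So, for all but a proportion $o(1)$ of the triples $(m_1,s,s')$, this bound holds at half the times of $m_1$. As $g$ is Lipschitz and $\sigma\gtrapprox\delta$, it holds on a set $\Theta\subset I$ with $|\Theta|\gtrapprox1$.

The function $g$ belongs to the span of the wedge products of Jacobi fields along $m_1$. This is a space of analytic functions of dimension at most six, and after localizing its dimension is independent of $m_1$. By compactness, the elements of norm one in these spaces vanish to uniformly bounded order. This gives the Remez inequality $\|g\|_{C^3(I)}\lesssim|\Theta|^{-C}\sup_\Theta|g|$. Hence $\|g\|_{C^3(I)}\lessapprox\sigma$.

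Let $P$ be parallel transport from time $s$, and put $\tilde g=g/\det P$ and $z=y_{s'}(s)$. The Jacobi equation gives
\[
\tilde g'(s)=n\wedge z,\qquad\tilde g'''(s)=\cR n\wedge z+3\,n\wedge\cR z .
\]
By the first identity, $z$ differs from $\pm|z|n$ by $\lessapprox\sigma$. The second then gives $2|z|\,|n\wedge\cR n|\lessapprox\sigma$. Since $|z|\sim|s-s'|\gtrapprox1$, we are done.

\medskip\noindent\emph{Case 3: $\dim Z=4$, $\cR$ is scalar and $Q\equiv0$.}
Here $y_s(t)$ is a multiple of the parallel transport of $n(m_1,s)$, and $|y_s(t)|\gtrapprox1$. In Lemma \ref{match}, fix for each $m_1$ the time $s$ with the smallest conditional probability of failure. This gives a parallel field along $m_1$, depending only on $m_1$, that makes an angle $\lessapprox\sigma$ with the chord.

So $m_2$ lies within $\lessapprox\sigma\theta$ of the surface given by Lemma \ref{scalar}(a). By \eqref{leafcount} and Lemma \ref{count}(a), $\nu\lessapprox\sigma$. This contradicts \eqref{sigma}.

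\medskip\noindent\emph{Case 4: $\dim Z=4$, $\cR$ is scalar and $Q\not\equiv0$.}
Work in the velocity plane over $(X(m_1,t),t)$. Put $v=v(m_1,t)$, $\hat u=u/|u|$ and
\[
\cC_1=\int_0^1(1-r)^2Q(v+ru;\hat u)\,dr,\qquad\cC_2=\int_0^1r^2Q(v+ru;\hat u)\,dr .
\]
We claim that
\begin{equation}\label{claim}
\max(|\cC_1|,|\cC_2|)\gtrapprox\min(\theta^3,J^4).
\end{equation}

Fix a small constant $b$, and take $Z$ so small that $|u|\ll b$. If $\hat u$ makes an angle at least $b$ with every root at $v$, then $|\cC_1|\gtrsim1$. Otherwise $\hat u$ is close to one root $e$, of multiplicity $j$. Put $\varphi(r)=\hat u\wedge e(v+ru)$. By Lemma \ref{scalar}(b),
\[
Q(v+ru;\hat u)=a\,(1+O(|u|))\,\varphi(r)^j,\qquad|a|\sim1 .
\]

Suppose that $e$ is curved. Then $j\le3$, and $\varphi(r)=a_0+a_1r+O(b|u|)$ with $|a_1|\sim|u|$. The two integrals
\[
\int_0^1(1-r)^2(a_0+a_1r)^j\,dr,\qquad\int_0^1r^2(a_0+a_1r)^j\,dr
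\]
vanish together only if $a_0=a_1=0$. This is clear for even $j$. For odd $j$ their difference is $\int_0^1(2r-1)(a_0+a_1r)^j\,dr$, which by monotonicity vanishes only if $a_1=0$. By homogeneity and compactness, the larger of the two is $\gtrsim(|a_0|+|a_1|)^j$ in absolute value. For small $b$ this dominates the error terms, so $\max(|\cC_1|,|\cC_2|)\gtrsim|u|^3\gtrapprox\theta^3$.

Suppose that $e$ is straight, with corresponding submersion $h_i$. Then $|\varphi'|\lesssim|u||\varphi|$, so $\varphi(r)\sim\varphi(0)$ and $|\cC_1|\gtrsim|\varphi(0)|^4$. The leaf through $m_1$ contains the segment of direction $e$, and so
\[
|h_i(m_2)-h_i(m_1)|\lesssim\theta|\varphi(0)|+\delta .
\]
By \eqref{nc}, $\theta|\varphi(0)|+\delta\gtrapprox\theta_i\ge J\theta$. Since $J\theta\gtrapprox\nu\theta\ge\delta^{1/6}$, we get $|\varphi(0)|\gtrapprox J$. This proves \eqref{claim}.

Exchanging $m_1$ and $m_2$ preserves the distribution of $(m_1,m_2,t)$, and exchanges $\cC_1$ and $\cC_2$ up to $O(\delta)$. Replacing $m_1$ by $m(t)$ changes $\cC_1$ by $\lessapprox\delta/\theta$. Both errors are negligible, because $\theta\min(\theta^3,J^4)\gtrapprox\delta^{2/3}$. Therefore, by Lemma \ref{scalar}(c), the direction of $\dot c$ frequently turns at time $t$ at a rate
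\[
\gtrapprox\Lambda:=\theta^2\min(\theta^3,J^4).
\]

Consider the times at which this bound, the bound $|\dot c|\gtrapprox\theta$ and \eqref{instrip} all hold. They form $O(1)$ intervals, which we may subdivide so that the angle between $\dot c$ and the axis stays in one quadrant on each. On such an interval of length $\ell$, the signed distance from $c$ to the axis changes by $\gtrapprox\theta\Lambda\ell^2$. Hence $\ell\lessapprox(\rho/(\theta\Lambda))^{1/2}$.

Parts (b) and (c) of Lemma \ref{count} now give
\[
\nu^4\lessapprox\frac{J^2\rho}{\theta\Lambda}\lessapprox\frac{J^3\delta}{\nu\theta\Lambda},
\qquad\text{that is,}\qquad
\nu^5\theta^3\min(\theta^3,J^4)\lessapprox J^3\delta .
\]
So either $\nu^5\theta^6\lessapprox\delta$ or $\nu^5J\theta^3\lessapprox\delta$. Since $\nu\lessapprox J\le1$ and $\theta\lesssim1$, each alternative implies $(\nu\theta)^6\lessapprox\delta$. This contradicts \eqref{aim}.

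\medskip
Theorem \ref{gap} is proved. By Lemma \ref{nograph} it applies to the phase \eqref{phase}, so $\dim_HK\ge13/6$ for the set constructed in Section 2. This completes the proof of Theorem \ref{main}. \qed

\end{document}
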